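\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\renewenvironment{proof}{\noindent{\bf Proof:}}{\mbox{}\hfill $\Box$\medskip}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Wh}{\mathrm{Wh}}

\title{Periodic cyclic homology and the Whitehead group of a torsion free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be any torsion free group and let $u$ be an invertible matrix over $\Z G$. We show that there is a trivial unit $\pm g$ such that $\det\rho(u)=\det\rho(\pm g)$ for every finite dimensional representation $\rho$ of $G$ over every field. Consequently Reidemeister torsion is a homotopy invariant of finite complexes with torsion free fundamental group. The proof combines a $p$-local nilpotence theorem for the inhomogeneous part of cyclic cohomology with the transcendence of the $p$-adic exponential function.
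\end{abstract}

\section{Introduction}

By the theorems of Burghelea \cite{Bu} and Nistor \cite{Ni}, the cyclic complex of a group ring or crossed product has one summand for each conjugacy class of the group $G$. The summands of the torsion elements are computed by group homology, and Puschnigg \cite{Pu} has given explicit formulas for them in the periodic theory. The other summands form the inhomogeneous part. It is much less well understood. For an element $v$ of infinite order with centralizer $Z_v$ it is governed by the central extension
$$
1\to v^{\Z}\to Z_v\to N_v\to 1.
\eqno(1.1)
$$
The class $[v]$ contributes $H^*(N_v)$ to the cyclic cohomology of the group ring, and Connes' operator $S$ is multiplication by the class $\alpha\in H^2(N_v)$ of (1.1). Burghelea conjectured that these contributions disappear in the periodic theory, in characteristic zero, if $G$ has a finite classifying space. For general groups they do not \cite{Bu},\cite{EM}.\\
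\\
Much of the interest in the inhomogeneous part comes from algebraic $K$-theory. Eckmann \cite{Ec} observed that its vanishing implies the Bass conjecture on traces of idempotents, which is a statement about $K_0$. The Bass conjecture has recently been proved for all groups in \cite{OA}. The present paper deals with $K_1$.\\
\\
The central conjecture about $K_1$ asserts that the Whitehead group
$$
\Wh(G)\,=\,K_1(\Z G)/\{\pm g,\ g\in G\}
\eqno(1.2)
$$
of a torsion free group is zero. It is known for many groups, for example for hyperbolic ones \cite{BLR}, by methods which depend on the geometry or the structure of the group; see \cite{LR} for a survey. The general results obtained by trace methods \cite{BHM},\cite{LRRV} are injectivity theorems, so they bound $K$-groups from below. We obtain a bound from above, valid for all torsion free groups.

The classical way to detect an element of $\Wh(G)$ is to take its determinant in a representation. Our main result, Theorem 4.3, says that this never succeeds. {\it If $G$ is torsion free and $u\in GL_n(\Z G)$, then there is a trivial unit $\pm g$ such that
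$$
\det\rho(u)\,=\,\det\rho(\pm g)
\eqno(1.3)
$$
for every finite dimensional representation $\rho$ of $G$ over every field.}\\
\\
It follows that Reidemeister torsion and Ray-Singer torsion are homotopy invariants whenever the fundamental group is torsion free (Corollary 4.5). This is the $K$-theoretic counterpart of the homotopy invariance of relative $\eta$-invariants studied by Weinberger \cite{We}. It follows also that every unit of $\Z G$ becomes trivial in the group ring of the abelianization of $G$, as the unit conjecture for $\Z G$ predicts (Corollary 4.4).\\
\\
The essential case of (1.3) is that of a homomorphism $\pi$ from $G$ onto a finite cyclic group $C$. Let $p$ be a prime dividing the order of $C$. After replacing $u$ by a power we may form the $p$-adic logarithm
$$
\log\det\pi(u)\,=\,\sum_{a\in C}\lambda_a\,a\,\in\,\Z_p[C].
\eqno(1.4)
$$
If $a$ generates $C$, then $\lambda_a$ is a secondary invariant of the Chern character of $u$. It comes from the conjugacy classes in $\pi^{-1}(a)$. These belong to the inhomogeneous part, and their groups $N_v$ have no $p$-torsion. The operator $S$ need not be nilpotent on such a class. But we show in Theorem 3.6 that on the subcomplex $\Omega^\ell_{[v]}$ of chains of word length at most $\ell$
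$$
S^m\,=\,0\ \text{ on }\ HC^*(\Omega^\ell_{[v]};\Z_{(p)})\quad\text{with}\quad m=o(\ell),
\eqno(1.5)
$$
uniformly in $v$. The Chern character of $u$ has length at most $j+1$ in degree $j$. So (1.5) allows us to compute $\lambda_a$ from finitely many of its components, and $\lambda_a$ turns out to be a rational number. On the other hand the character values of $\det\pi(u)$ are algebraic. Mahler's $p$-adic Hermite-Lindemann theorem \cite{Ma} then forces the relevant logarithms to vanish.\\
\\
The work closest to (1.5) is \cite{OA}. To the best of our knowledge the idea of killing high powers of $\alpha$ on chains with short steps, by cutting along hypersurfaces of small volume, originates there. Such cuts go back to Guth \cite{Gu} and Papasoglu \cite{Pa}, and the use of a Cantor system to make them equivariant follows Braun and Sauer \cite{BS} and Alpert \cite{Al}. For (1.4) a statement in characteristic zero is not enough: the prime $p$ must stay out of all denominators. We therefore construct the cuts by a procedure of finite range and average them with a $\Z_{(p)}$-valued measure. No result of the papers just mentioned is used.\\
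\\
We do not prove that $\Wh(G)$ vanishes, since nothing is said about classes all of whose determinants are trivial. Nor does (1.5) settle Burghelea's conjecture, which would require an exponent $m$ independent of $\ell$.

\section{Preliminaries}

\subsection{Cyclic cochains and the Chern character}

Let $\Omega(G)$ be the graded group of algebraic differential forms over $\Z G$, normalized by $d1=0$. In degree $j$ it is the free abelian group on the forms $g_0dg_1\ldots dg_j$ with $g_i\in G$ and $g_1,\ldots,g_j\neq 1$. It carries the operators $b$ and $B$ of Hochschild and Connes \cite{Lo}. By a subcomplex we mean a graded subgroup stable under both.

\begin{definition}
Let $M\subset\Omega(G)$ be a subcomplex and let $\Lambda$ be a commutative ring. A {\bf cochain} of degree at most $n$ is an additive map $\varphi:M\to\Lambda$ which vanishes on forms of degree larger than $n$. It is even (odd) if it vanishes on odd (even) forms. Its coboundary is
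$$
\partial\varphi\,=\,\varphi\circ(b+B).
\eqno(2.1)
$$
The {\bf cyclic cohomology} $HC^n(M;\Lambda)$ is the group of cocycles of degree at most $n$ and of the parity of $n$, modulo the coboundaries of cochains of the opposite parity and of degree at most $n-1$. The operator $S:HC^n(M;\Lambda)\to HC^{n+2}(M;\Lambda)$ is induced by the identity on cochains.
\end{definition}

The {\bf Chern character} $\ch(u)$ of $u\in GL_n(\Lambda G)$ is the sequence of forms
$$
\ch_{2k+1}(u)\,=\,(-1)^k\,k!\ \tr\left(u^{-1}du\,(du^{-1}du)^k\right)\,\in\,\Omega(G)\otimes\Lambda,\quad k\geq 0.
\eqno(2.2)
$$
It is natural in $G$ and $\Lambda$. It is an odd periodic cycle, by which we mean a sequence $z=(z_1,z_3,\ldots)$ with $bz_1=0$ and $bz_{j+2}+Bz_j=0$. An odd cochain $\varphi$ is evaluated on such a sequence by the finite sum $\varphi(z)=\sum_j\varphi(z_j)$.

\begin{lemma}
Let $z$ be an odd periodic cycle and let $M$ be a subcomplex such that $z_j\in M\otimes\Lambda$ for $j<2k+2m$. Suppose that $S^m$ vanishes on $HC^{2k-1}(M;\Lambda)$. Then $\varphi(z)=0$ for every odd cocycle $\varphi:M\to\Lambda$ of degree less than $2k$.
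\end{lemma}

\begin{proof}
By assumption $\varphi=\partial\chi$ for an even cochain $\chi$ of degree at most $2k+2m-2$. Put $z'=z_1+z_3+\ldots+z_{2k+2m-1}$. Then $(b+B)z'$ is homogeneous of degree $2k+2m$, so that $\varphi(z)=\varphi(z')=\chi((b+B)z')=0$.
\end{proof}

\subsection{Determinants}

For $u\in GL_n(\Z G)$ and a representation $\rho:G\to GL_d(k)$ over a commutative ring $k$ put
$$
\Delta_u(\rho)\,=\,\det\rho(u)\,\in\,k^\times.
\eqno(2.3)
$$
This is multiplicative in $u$ and in short exact sequences of representations. Over a field it is therefore defined for virtual representations. If $H\subset G$ is of finite index, then $\Z G$ is a free right $\Z H$-module of finite rank, and left multiplication by $u$ is given by an invertible matrix $u_H$ over $\Z H$. One has
$$
\Delta_u(\mathrm{Ind}_H^G\,\rho)\,=\,\Delta_{u_H}(\rho).
\eqno(2.4)
$$

We will need two classical theorems. For a finite group $Q$ let $SK_1(\Z Q)$ be the group of those classes in $K_1(\Z Q)$ which have determinant one in every complex representation of $Q$.

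\begin{theorem}
{\rm (Wall \cite{Wa}, see also \cite{Ol})} For a finite group $Q$ the group $SK_1(\Z Q)$ is finite, and the torsion subgroup of $K_1(\Z Q)$ is $\{\pm1\}\times Q^{\mathrm{ab}}\times SK_1(\Z Q)$.
\end{theorem}

\begin{theorem}
{\rm (Mahler \cite{Ma})} If $x\in\C_p$ is algebraic over $\Q$ and $0<\vert x\vert_p<p^{-1/(p-1)}$, then $\exp(x)$ is transcendental over $\Q$.
\end{theorem}

\section{Cyclic complexes of group rings}

\subsection{The homogeneous decomposition and the length filtration}

The complex $\Omega(G)$ is the normalized chain complex of the cyclic nerve $X$ of $G$, the cyclic set with $X_j=G^{j+1}$. The simplices $(g_0,\ldots,g_j)$ whose product lies in the conjugacy class $[v]$ form a connected component $X_{[v]}$. Accordingly
$$
\Omega(G)\,=\,\underset{[v]}{\bigoplus}\ \Omega_{[v]}.
\eqno(3.1)
$$
Suppose that $G$ is generated by a finite symmetric set $\Sigma$ containing the unit, and let $\vert g\vert$ be the word length. The {\bf length} of $(g_0,\ldots,g_j)$ is $\vert g_0\vert+\ldots+\vert g_j\vert$. No cyclic operator increases it. So the simplices of $X_{[v]}$ of length at most $\ell$ form a cyclic subset $X^\ell_{[v]}$, whose chains form a subcomplex $\Omega^\ell_{[v]}$.

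The circle group $\T$ acts on the geometric realization of a cyclic set. For a cyclic subset $X'\subset X$ with chain complex $M$ there is a natural isomorphism
$$
HC^*(M;\Lambda)\,\simeq\,H^*_{\T}(\vert X'\vert;\Lambda).
\eqno(3.2)
$$
It turns $S$ into multiplication by the Euler class $\alpha$, the image of a generator of $H^2(B\T;\Z)$. See \cite{Jo} and \cite[Chapter 7]{Lo}.

\begin{lemma}
Let $v$ be an element of a group $G$. If there is a homomorphism $\phi:G\to(\Lambda,+)$ such that $\phi(v)$ is a unit, then $\alpha=0$ in $H^2_{\T}(\vert X_{[v]}\vert;\Lambda)$.
\end{lemma}

\begin{proof}
The map $\vert X_{[v]}\vert\to BG$ which forgets $g_0$ sends the $\T$-orbit of the vertex $v$ to the loop $v$. So $\phi$ defines a class in $H^1(\vert X_{[v]}\vert;\Lambda)$ whose integral over the orbits is $\pm\phi(v)$. The Gysin sequence shows that $\phi(v)\alpha=0$.
\end{proof}

\subsection{Spaces of periodic paths}

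For the rest of this section we fix $\Sigma$, an element $v\in G$ of infinite order, and an integer $\ell\geq1$. We write
$$
N=N_v,\qquad\sigma=\vert\Sigma\vert,\qquad\beta=\log(2\sigma).
\eqno(3.3)
$$
Let $E$ be the cyclic set with $E_j=v^{\Z}\backslash G^{j+1}$, in which faces delete an entry, degeneracies repeat one, and the cyclic operator sends $(x_0,\ldots,x_j)$ to $(v^{-1}x_j,x_0,\ldots,x_{j-1})$. The group $N$ acts freely on $E$ by left translation. The map
$$
(x_0,\ldots,x_j)\,\mapsto\,(x_j^{-1}vx_0,\ x_0^{-1}x_1,\ \ldots,\ x_{j-1}^{-1}x_j)
\eqno(3.4)
$$
identifies $N\backslash E$ with $X_{[v]}$. Let $E^\ell$ be the preimage of $X^\ell_{[v]}$.

A point of the simplex $(x_0,\ldots,x_j)$ with barycentric coordinates $(t_0,\ldots,t_j)$ determines the step function on $[0,1)$ which takes the values $x_i$, one after the other, on intervals of length $t_i$. In this way $\vert E\vert$ becomes the space of step functions
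$$
\gamma:\R\to G,\qquad\gamma(t+1)=v\gamma(t),
\eqno(3.5)
$$
modulo $v^{\Z}$, and $\T=\R/\Z$ acts by translation of time. This action is free. Indeed, suppose that $\gamma(t+s)=v^k\gamma(t)$ for all $t$. The set of jumps of $\gamma$ is discrete, not empty, and invariant under translation by $1$ and by $s$. So $s=i/j$ is rational, and $v^i=v^{jk}$ shows that $s=k$ is an integer.

Put $Y=\vert E^\ell\vert/\T$. As $\T$ and $N$ both act freely on $\vert E^\ell\vert$,
$$
H^*_{\T}(\vert X^\ell_{[v]}\vert;\Lambda)\,\simeq\,H^*_{\T\times N}(\vert E^\ell\vert;\Lambda)\,\simeq\,H^*_N(Y;\Lambda).
\eqno(3.6)
$$
The same holds without the bound on the length. The space $\vert E\vert=v^{\Z}\backslash EG$ is homotopy equivalent to any one of its $\T$-orbits, so $\vert E\vert/\T$ is weakly contractible. It follows that the class $\alpha\in H^2_N(Y;\Z)$ is pulled back from $H^2(N;\Z)$.\\
\\
The space $Y$ is a locally finite $CW$-complex. An open $j$-cell consists of the paths which run through a given sequence of values with $j+1$ jumps per period. It is an open simplex, parametrized by the jump times $s_0<\ldots<s_j<s_0+1$ modulo simultaneous translation. Let $\ell_i\geq1$ be the word length of the jump at time $s_i$, so that $\sum\ell_i\leq\ell$. We equip the open cell with the quotient of the Euclidean metric
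$$
\ell\,\sum_{i=0}^j\,\ell_i\,ds_i^2.
\eqno(3.7)
$$
These metrics are $N$-invariant. They do not match along faces, and we will not need them to. Putting $s_0=0$ and using the inequality of the arithmetic and geometric means, we see that an $n$-cell has volume at most
$$
\frac{1}{n!}\,\prod_{i=1}^n(\ell\,\ell_i)^{1/2}\,\leq\,\frac{1}{n!}\left(\frac{\ell^2}{n}\right)^{n/2}.
\eqno(3.8)
$$

Let $d$ be the quotient of the left invariant word metric on $v^{\Z}\backslash G$. A ball of radius $r$ has at most $\sigma^r$ points, whence
$$
\sum_{x}\,e^{-\beta d(o,x)}\,\leq\,2\quad\text{for every } o.
\eqno(3.9)
$$
Modulo $v^{\Z}$ the paths in $Y$ take their values in the set $V$ of cosets $v^{\Z}x$ with $\vert x^{-1}vx\vert\leq\ell$. The group $N$ acts freely and isometrically on $V$, with finitely many orbits. For $x\in V$ we define a continuous proper function on $Y$ by
$$
D_x(\gamma)\,=\,\int_0^1 d(\gamma(t),x)\,dt.
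\eqno(3.10)
$$
It is affine on each cell with $\vert\partial D_x/\partial s_i\vert\leq\ell_i$. By the Cauchy-Schwarz inequality it is therefore $1$-Lipschitz on each cell for the metric (3.7). Moreover
$$
D_x+D_y\,\geq\,d(x,y),\qquad\text{and}\qquad D_x(\gamma)<\ell\ \text{ if $x$ is a value of $\gamma$.}
\eqno(3.11)
$$

A subset $W\subset Y$ is {\bf polyhedral} if it meets each open cell in a finite union of relatively open convex polyhedra. If $\dim W\leq k$, we denote by $\vol_k$ the $k$-dimensional volume on $W$, computed in each open cell separately. In particular $\vol_0$ is the counting measure. Let $g$ be piecewise affine and $\kappa$-Lipschitz on each cell. Then almost all level sets of $g$ in $W$ have dimension at most $k-1$, and for measurable $h\geq0$ the coarea formula gives
$$
\int_{\R}\,\int_{W\cap\{g=t\}}h\ d\vol_{k-1}\,dt\,\leq\,\kappa\int_W h\ d\vol_k.
\eqno(3.12)
$$
We will measure $W$ by the weighted volumes
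$$
\Phi^k_o(W)\,=\,\int_W e^{-\beta D_o}\,d\vol_k,\qquad o\in V.
\eqno(3.13)
$$

\begin{lemma}
The $n$-skeleton $Y_n$ of $Y$ satisfies, for all $o\in V$,
$$
\Phi^n_o(Y_n)\,\leq\,\epsilon_n:=\,\frac{2e^{2\beta\ell}}{n!}\left(\frac{\ell^2}{n}\right)^{n/2}.
\eqno(3.14)
$$
\end{lemma}

\begin{proof}
A cell whose paths take a given value $x$ is determined by the sequence of jumps following $x$. This sequence can be encoded by a word of length $\ell$ in $\Sigma$ together with a set of marked letters. So there are at most $(2\sigma)^\ell=e^{\beta\ell}$ such cells. On each of them $D_o\geq d(o,x)-\ell$ by (3.11). Now apply (3.8) and sum over $x$ using (3.9).
\end{proof}

\subsection{Cuts}

Fix an integer $r\geq 2$ so large that
$$
\sigma^{2\ell+r}\,e^{-\beta(r-2)}\,=\,\sigma^{2\ell+2}\,2^{2-r}\,\leq\,1.
\eqno(3.15)
$$

\begin{definition}
Let $k\geq1$, let $W\subset Y$ be polyhedral of dimension at most $k$, and let $x\in V$. A {\bf cut} of $W$ around $x$ is a partition $W=W_-\sqcup F\sqcup W_+$ into polyhedral sets such that $W_-$ and $W_+$ are open in $W$, $\dim F\leq k-1$, and
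$$
W\cap\{D_x<\ell\}\subset W_-,\qquad W\cap\{D_x>\ell+r\}\subset W_+.
\eqno(3.16)
$$
\end{definition}

The point of the next lemma is that a single cut is good for all base points $o$.

\begin{lemma}
For every $\delta>0$ there is a cut of $W$ around $x$ such that for all $o\in V$
$$
\begin{array}{rcl}
\Phi^{k-1}_o(F) & \leq & (3\beta+1)\,\Phi^k_o(W_-)\,+\,\delta\, e^{-\beta d(o,x)}\\
 & & \\
 & & +\ e^{-\beta(r-2)}\,\Phi^k_o(W\cap\{D_x\leq\ell+r\}).
\end{array}
\eqno(3.17)
$$
\end{lemma}

\begin{proof}
Put $f=D_x-\ell$ and $f_+=\max(f,0)$. Almost every level set $\{f=t\}$ with $0<t<r$ defines a cut. The energy
$$
\vol_{k-1}(F)-2\beta\,\vol_k(W_-)
\eqno(3.18)
$$
of a cut is finite and bounded below, because $W_-\cup F$ lies in the compact set $\{f\leq r\}$. Choose a cut whose energy exceeds the infimum by at most $\eta>0$.

Let $g$ be continuous and piecewise affine with $\dim(W\cap\{g=0\})\leq k-1$. If $g>0$ on $\{f<0\}$, then
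$$
W_-\cap\{g>0\},\quad(F\cap\{g\geq0\})\cup(W_-\cap\{g=0\}),\quad W_+\cup(W\cap\{g<0\})
$$
is again a cut. Comparing energies, we find
$$
\vol_{k-1}(F\cap\{g<0\})\leq\vol_{k-1}(W_-\cap\{g=0\})+2\beta\,\vol_k(W_-\cap\{g<0\})+\eta.
\eqno(3.19)
$$
If instead $g>0$ on $\{f>r\}$, we may move $W\cap\{g<0\}$ to $W_-$ in the same way. This gives
$$
\vol_{k-1}(F\cap\{g<0\})\leq\vol_{k-1}(W_+\cap\{g=0\})-2\beta\,\vol_k(W_+\cap\{g<0\})+\eta.
\eqno(3.20)
$$
Now let $o\in V$. Put $a=d(o,x)-\ell-r$ and $D=D_o-a$. By (3.11) we have $D\geq0$ on $\{f\leq r\}$.

Apply (3.19) to $g=\max(D-s,\,t-f)$ and integrate over $s>0$ and $0<t<1$ against the probability measure $\beta e^{-\beta s}ds\,dt$. A point of $\{f\leq r\}$ satisfies $g<0$ with probability $e^{-\beta D}\min(1,f_+)$. The set $\{g=0\}$ is contained in the union of $\{D=s\}$ and $\{f=t,\,D\leq s\}$. By (3.12) these contribute at most $\beta$ times and once the integral of $e^{-\beta D}$ over $W_-$, respectively. After multiplication by $e^{-\beta a}$ we obtain
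$$
\Phi^{k-1}_o(F\cap\{f\geq1\})\,\leq\,(3\beta+1)\,\Phi^k_o(W_-)+\eta\,e^{-\beta a}.
\eqno(3.21)
$$

Next apply (3.20) to $g=\max(D+f_+-s,\,f-t)$ and integrate over $s>0$ and $r-1<t<r$ against $\beta e^{-\beta s}ds\,dt$. A point satisfies $g<0$ with probability
$$
\zeta\,=\,e^{-\beta(D+f_+)}\min(1,(r-f)_+).
$$
The set $\{g=0\}$ is the union of $\{D+f_+=s,\,f\leq t\}$ and $\{f=t,\,D+f_+\leq s\}$. As $D+f_+$ is $2$-Lipschitz, the first part contributes at most $2\beta\int_{W_+}\zeta\,d\vol_k$. This is cancelled by the negative term of (3.20). The second part contributes at most $e^{-\beta(r-1)}$ times the integral of $e^{-\beta D}$ over $W\cap\{f\leq r\}$. Since $\zeta\geq e^{-\beta}e^{-\beta D}$ on $\{f\leq1\}$, we obtain
$$
\Phi^{k-1}_o(F\cap\{f\leq1\})\,\leq\,e^{-\beta(r-2)}\,\Phi^k_o(W\cap\{f\leq r\})+\eta\,e^{\beta}e^{-\beta a}.
\eqno(3.22)
$$
The sum of (3.21) and (3.22) is (3.17), provided that $\eta\,(1+e^\beta)\,e^{\beta(\ell+r)}=\delta$.
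\end{proof}

We want to cut around all points of $V$, in an order which is compatible with the action of $N$. The next lemma provides such orders. It is the only place where the prime $p$ enters in this section.

\begin{lemma}
Let $p$ be a prime such that $N$ has no element of order $p$. Then there is a totally disconnected compact metrizable $N$-space $\K$ with the following properties.
\begin{itemize}
\item[i)] The constants are a direct summand of the $N$-module $C(\K,\Z_{(p)})$ of locally constant functions.
\item[ii)] There is a locally constant $N$-invariant map $\mathrm{col}$ from $V\times\K$ to a finite set such that $\mathrm{col}(x,c)\neq\mathrm{col}(y,c)$ whenever $0<d(x,y)\leq2(\ell+r)$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose representatives $x_i$ for the finitely many $N$-orbits in $V$. Let $T$ be the finite set of all $t\in N\setminus\{1\}$ such that $d(x_i,tx_i)\leq2(\ell+r)$ for some $i$. For $t\in T$ let $k_t$ be the order of $t$ if this is finite, and a prime different from $p$ otherwise. Then $k_t\geq2$ is prime to $p$. The space
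$$
\K_t\,=\,\{c:N\to\Z/k_t\ \vert\ c(gt)=c(g)+1\text{ for all }g\in N\}
\eqno(3.23)
$$
is a product of sets with $k_t$ elements, one for each coset $g\,t^{\Z}$. The product of the uniform probability measures is invariant under left translation, and its values on compact open sets lie in $\Z[1/k_t]$. Put $\K=\prod_{t\in T}\K_t$. Integration against the product measure proves i). The map $\mathrm{col}(gx_i,c)=(i,(c_t(g))_{t\in T})$ satisfies ii).
\end{proof}

\subsection{The inhomogeneous part}

\begin{theorem}
For all $\sigma$ and $L$ there is an integer $m_0\geq1$ with the following property. Let $G$ be a group with a symmetric generating set of $\sigma$ elements containing the unit, let $v\in G$ be of infinite order, and let $p$ be a prime such that $N_v$ has no element of order $p$. If $m\geq m_0$ and $\ell\leq Lm$, then
$$
S^m\,=\,0\quad\text{on}\quad HC^*(\Omega^\ell_{[v]};\Lambda)
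\eqno(3.24)
$$
for every commutative $\Z_{(p)}$-algebra $\Lambda$.
\end{theorem}

\begin{proof}
Put $n=2m$. Since $\ell\leq Ln$ and $n!\geq(n/e)^n$, we have
$$
(3\beta+3)^n\,\epsilon_n\,e^{\beta\ell}\,\leq\,2\left(\frac{(3\beta+3)\,e^{3\beta L+1}L}{\sqrt n}\right)^n.
\eqno(3.25)
$$
Choose $m_0$ such that the right hand side is less than one for $m\geq m_0$. By (3.2) and (3.6) it suffices to show that $\alpha^m=0$ in $H^n_N(Y;\Z_{(p)})$. Let $\K$ be as in Lemma 3.5.\\
Step 1:\\
We construct for every $c\in\K$ closed polyhedral sets
$$
Y_n=P_n(c)\supset P_{n-1}(c)\supset\ldots\supset P_0(c),\qquad\dim P_k(c)\leq k,
$$
and partitions
$$
P_k(c)\setminus P_{k-1}(c)\,=\,\underset{x\in V}{\bigsqcup}\,A_{k,x}(c),\qquad A_{k,x}(c)\subset\{D_x\leq\ell+r\},
\eqno(3.26)
$$
into open subsets of $P_k(c)$. They will satisfy $A_{k,gx}(gc)=gA_{k,x}(c)$ for $g\in N$, and $A_{k,x}(c)$ will be a locally constant function of $c$.

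First fix, for all $k$, $x$ and $W$, a cut of $W$ around $x$ as in Lemma 3.4 with $\delta=\epsilon_n/2$. We choose it so that $W_-$ and $F$ depend on $W$ only through $W\cap\{D_x<\ell+r+1\}$. As $N$ acts freely on $V$, these choices can be made $N$-equivariantly.

Suppose that $P_k(c)$ has been defined, with $k\geq1$. Start with $W=P_k(c)$ and treat the finitely many colours one after the other, in a fixed order. When a colour is treated, take the chosen cut of the current set $W$ around each $x$ for which $\mathrm{col}(x,c)$ is this colour. Put $A_{k,x}(c)=W_-$ and $F_x=F$, and remove all these sets from $W$. For distinct points of the same colour the sets $\{D_x\leq\ell+r\}$ are disjoint by (3.11), and they form a locally finite family. So the removed sets are pairwise disjoint, and $W$ remains polyhedral and open in $P_k(c)$. By (3.11) the sets $\{D_x<\ell\}$ cover $Y$. Hence nothing is left after the last colour. We put
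$$
P_{k-1}(c)\,=\,\underset{x\in V}{\bigcup}\,F_x,
$$
and (3.26) follows. The construction is equivariant. It has finitely many stages, and at each stage a cut depends only on the cuts made before at bounded distance. Thus $A_{k,x}(c)$ depends only on the colours of finitely many points, so it is locally constant in $c$.\\
Step 2:\\
We show that $P_0(c)$ is empty. By (3.11) a point of $Y$ lies in $\{D_x\leq\ell+r\}$ for at most $\sigma^{2\ell+r}$ elements $x\in V$. Sum (3.17) over all $x$. The disjointness of the sets $A_{k,x}(c)$, together with (3.15) and (3.9), gives
$$
\Phi^{k-1}_o(P_{k-1}(c))\,\leq\,(3\beta+2)\,\Phi^k_o(P_k(c))+\epsilon_n.
\eqno(3.27)
$$
By Lemma 3.2, descending induction on $k$, and (3.25), we conclude that
$$
\Phi^0_o(P_0(c))\,\leq\,(3\beta+3)^n\epsilon_n\,<\,e^{-\beta\ell}
\eqno(3.28)
$$
for all $o\in V$. But if $\gamma\in P_0(c)$ and $o$ is a value of $\gamma$, then $\gamma$ alone contributes more than $e^{-\beta\ell}$ to the left hand side.\\
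Step 3:\\
Let $J$ be the join of $n$ copies of $V$. This is a free $N$-complex of dimension at most $n-1$. We construct an $N$-map
$$
Y_n\times\K\,\longrightarrow\,J.
\eqno(3.29)
$$
By Step 2 the sets $A_{k,x}=\{(\gamma,c)\,\vert\,\gamma\in A_{k,x}(c)\}$, where $1\leq k\leq n$ and $x\in V$, cover $Y_n\times\K$. By Step 1 the set $A_{k,x}$ does not meet the closure of $A_{k,y}$ for $y\neq x$. Choose continuous functions $h_{k,x}:Y_n\times\K\to[0,1]$ which vanish exactly on the closure of $A_{k,x}$ and equal one where $D_x\geq\ell+r+1$. This too can be done equivariantly. Put
$$
\phi_{k,x}\,=\,\max\Big(0,\ \underset{y\neq x}{\min}\,h_{k,y}-h_{k,x}\Big),
$$
where an empty minimum is read as one. These functions are continuous and form a locally finite family, and $\phi_{k,x}$ is positive on $A_{k,x}$. For each $k$ at most one of them is non-zero at a given point. After division by their sum they are the barycentric coordinates of a map (3.29).\\
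Step 4:\\
We use sheaf cohomology of Borel constructions. As $H^n_N(J;\Z_{(p)})=0$, Step 3 shows that the composition
$$
H^n(N;\Z_{(p)})\to H^n_N(Y;\Z_{(p)})\to H^n_N(Y_n;\Z_{(p)})\to H^n_N(Y_n\times\K;\Z_{(p)})
\eqno(3.30)
$$
is zero. The second arrow is injective, because $Y_n$ is the $n$-skeleton of $Y$. The Borel construction of $Y_n\times\K$ is a bundle over that of $Y_n$ with compact totally disconnected fibre $\K$. Hence the last group is $H^n_N(Y_n;C(\K,\Z_{(p)}))$, and the third arrow is injective by Lemma 3.5 i). So the first arrow vanishes. Its image contains $\alpha^m$, and the theorem follows.
\end{proof}

\begin{remark}
If $\Z_{(p)}$ is replaced by $\Q$, then Lemma 3.5 and Theorem 3.6 hold, with the same proofs, without any condition on the torsion of $N_v$.
\end{remark}

\section{The Whitehead group of a torsion free group}

\subsection{The $p$-adic logarithm}

\begin{theorem}
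Let $G$ be a torsion free group, let $\pi:G\to C$ be a homomorphism to a finite cyclic group, and let $p$ be a prime dividing the order of $C$. Let $u\in GL_n(\Z G)$ satisfy $\pi(u)\equiv1$ modulo $p^2$, and write
$$
\log\det\pi(u)\,=\,\sum_{a\in C}\lambda_a\,a\,\in\,p^2\,\Z_p[C].
\eqno(4.1)
$$
Then $\lambda_a$ is a rational number for every generator $a$ of $C$.
\end{theorem}

\begin{proof}
We may assume that $G$ is generated by a finite symmetric set $\Sigma$ which contains the unit and the supports of the entries of $u$ and $u^{-1}$. Fix a generator $a$ of $C$.

For any group $H$ equipped with a homomorphism to $C$, let $M(H)\subset\Omega(H)$ be the sum of the complexes $\Omega_{[v]}$ over the classes lying above $a$. Let $\tau$ be the cocycle of degree zero on $M(H)$ which takes the value one on each group element. By a {\bf primitive} we mean an odd cochain $\psi$ with $\partial\psi=\tau$. A primitive of degree less than $2m$ exists on a subcomplex if and only if $S^m$ kills the class of $\tau$ there. The difference of two primitives is an odd cocycle. For an invertible matrix $w$ over a group ring of $H$ we denote by $z(w)$ the $M(H)$-component of $\ch(w)$. All of this is natural for homomorphisms over $C$.\\
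Step 1:\\
Let $v\in G$ with $\pi(v)=a$. Then $v$ is of infinite order. It is not a $p$-th power, because $a$ is not a $p$-th power in $C$. We claim that $N_v$ has no element of order $p$. Let $g\in Z_v$ and $g^p=v^k$. If $k$ were prime to $p$, say $ik+jp=1$, we would have $v=(g^iv^j)^p$. So $p$ divides $k$. Then $(gv^{-k/p})^p=1$, and therefore $g\in v^{\Z}$.

Let $M^\ell\subset M(G)$ be the subcomplex of chains of length at most $\ell$. By Theorem 3.6 with $L=6$ there is an $m_0$ such that
$$
S^m=0\quad\text{on}\quad HC^*(M^{6m};\Lambda)
\eqno(4.2)
$$
for all $m\geq m_0$ and all commutative $\Z_{(p)}$-algebras $\Lambda$. By (2.2) the component $z_j(u)$ lies in $M^{j+1}$. So Lemma 2.2 applies with $k=2m$. It shows for $m\geq m_0$ that
$$
\begin{array}{c}
\text{all primitives $M^{6m}\to\Lambda$ of degree less than $4m$}\\
\text{take the same value on $z(u)$.}
\end{array}
\eqno(4.3)
$$
Step 2:\\
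By (4.2) there is for each $m\geq m_0$ a primitive $\psi_m:M^{6m}\to\Z_{(p)}$ of degree less than $2m$. Apply (4.3) to $\psi_m$ and to the restriction of $\psi_{m+1}$. We find that the number
$$
\mu\,=\,\psi_m(z(u))\,\in\,\Z_{(p)}
\eqno(4.4)
$$
does not depend on $m$. We will prove that $\mu\equiv\lambda_a$ modulo $p^\nu$ for every $\nu\geq1$. From now on $\Lambda=\Z/p^\nu$.\\
Step 3:\\
There is a homomorphism $C\to\Z/p$ sending $a$ to $1$. By Lemma 3.1 the integral Euler class of the component $X_{[a]}$ of the cyclic nerve of $C$ is divisible by $p$. Its $\nu$-th power therefore vanishes with coefficients in $\Lambda$. So there is a primitive $\psi_C:M(C)\to\Lambda$ of degree less than $2\nu$. Apply (4.3), with $m\geq\max(m_0,\nu)$, to the pullback of $\psi_C$ and to the reduction of $\psi_m$. This gives
$$
\mu\,\equiv\,\psi_C(z(\pi(u)))\quad\mathrm{mod}\ p^\nu.
\eqno(4.5)
$$
Step 4:\\
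The right hand side of (4.5) no longer involves $G$. We compute it on the infinite cyclic group $t^{\Z}$, mapped to $C$ by $t\mapsto a$. Lift $\pi(u)$ to a matrix $w\in1+p^2M_n(\Z[t,t^{-1}])$. It is invertible over the $p$-adic completion of $\Z[t,t^{-1}]$, hence over $\Lambda[t,t^{-1}]$. The complex $M(t^{\Z})$ is the sum of the $\Omega_{[t^k]}$ with $k\equiv1$ modulo $\vert C\vert$, and these integers $k$ are units in $\Lambda$. The formula
$$
\psi(t^i\,dt^j)\,=\,\frac{j}{i+j}
\eqno(4.6)
$$
defines a primitive $\psi:M(t^{\Z})\to\Lambda$ of degree one: we have $\psi(Bt^k)=\psi(dt^k)=1$ and
$$
\psi(b(t^h\,dt^i\,dt^j))\,=\,\frac{j-(i+j)+i}{h+i+j}\,=\,0.
$$
By Lemma 3.1 the operator $S$ vanishes on $HC^*(M(t^{\Z});\Lambda)$. So by Lemma 2.2 the cochain $\psi$ and the pullback of $\psi_C$ agree on $z(w)$. Write $[\,\cdot\,]_k$ for the coefficient of $t^k$. Since $\tr(w^{-1}\,t\frac{dw}{dt})=t\frac{d}{dt}\log\det w$, we obtain modulo $p^\nu$
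$$
\psi_C(z(\pi(u)))\,\equiv\,\sum_k\frac1k\left[\tr\Big(w^{-1}\,t\frac{dw}{dt}\Big)\right]_k\,\equiv\,\sum_k\,[\log\det w]_k\,=\,\lambda_a.
\eqno(4.7)
$$
Here the sums run over all $k\equiv1$ modulo $\vert C\vert$. By (4.5) and (4.7) we have $\lambda_a=\mu\in\Z_{(p)}$.
\end{proof}

\subsection{Representations with finite image}

\begin{prop}
Let $G$ be a torsion free group and let $u\in GL_n(\Z G)$. Then $\Delta_u(\rho)$ is a root of unity for every complex representation $\rho$ of $G$ with finite image.
\end{prop}

\begin{proof}
All representations in question are defined over $\overline{\Q}$.\\
Step 1:\\
Let $\pi:G\to C$ be a homomorphism onto a finite cyclic group. Let $\xi=\sum_\chi n_\chi\chi$ be a virtual character of $C$ which vanishes outside the set of generators, the sum being taken over the irreducible characters. We show that $\Delta_u(\xi)$ is a root of unity.

If $C$ is trivial, then $\Delta_u(\xi)=\pm1$. Otherwise choose a prime $p$ dividing $\vert C\vert$ and an embedding $\overline{\Q}\subset\C_p$. As $GL_n((\Z/p^2)[C])$ is finite, we may replace $u$ by a power and assume that $\pi(u)\equiv1$ modulo $p^2$. With the notation of (4.1),
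$$
\Delta_u(\xi)\,=\,\prod_\chi\chi(\det\pi(u))^{n_\chi}\,=\,\exp(x),\qquad x=\sum_{a\in C}\xi(a)\lambda_a.
\eqno(4.8)
$$
Here $\vert x\vert_p\leq p^{-2}$, and $x$ is algebraic by Theorem 4.1. The left hand side of (4.8) is algebraic as well. Theorem 2.4 implies that $x=0$, so that $\Delta_u(\xi)=1$.\\
Step 2:\\
Let $Q$ be a finite quotient of $G$. We claim that every character of $Q$ is a rational linear combination of virtual characters $\mathrm{Ind}_C^Q\,\xi$, where $C\subset Q$ is cyclic and $\xi$ is as in Step 1. By Artin's theorem it suffices to check this for a character $\chi$ of a cyclic group $Q$. The characteristic function $\theta_C$ of the set of generators of $C$ is a rational combination of characters of $C$ \cite[Chapter 9]{Se}, and
$$
\chi\,=\,\sum_{C\subset Q}\,\frac{1}{[Q:C]}\ \mathrm{Ind}_C^Q(\theta_C\cdot\chi\vert_C).
\eqno(4.9)
$$
This proves the claim. The preimage $H\subset G$ of $C$ is torsion free, and $\Delta_u(\mathrm{Ind}_C^Q\,\xi)=\Delta_{u_H}(\xi)$ by (2.4). This is a root of unity by Step 1.
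\end{proof}

\subsection{Arbitrary representations}

\begin{theorem}
Let $G$ be a torsion free group and let $u\in GL_n(\Z G)$. Then there are a sign $\varepsilon$ and an element $g\in G$ such that
$$
\det\rho(u)\,=\,\det\rho(\varepsilon g)
\eqno(4.10)
$$
for every field $k$ and every representation $\rho:G\to GL_d(k)$.
\end{theorem}

\begin{proof}
We may assume that $G$ is finitely generated. We may also multiply $u$ by diagonal matrices of trivial units. In particular we can arrange that $\Delta_u$ equals one on the trivial representation.\\
Step 1:\\
Let $Q$ be a finite quotient of $G$. By Proposition 4.2 a power of the class of $u$ in $K_1(\Z Q)$ lies in $SK_1(\Z Q)$. Theorem 2.3 shows first that this class is of finite order, and then that there is an element $g_Q\in Q^{\mathrm{ab}}$ with
$$
\Delta_u(\rho)\,=\,\det\rho(g_Q)
\eqno(4.11)
$$
for all complex representations $\rho$ of $Q$.

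Let $\overline u\in\Z[G^{\mathrm{ab}}]$ be the determinant of the image of $u$. By (4.11) it maps to $g_Q$ in $\Z[Q^{\mathrm{ab}}]$. Some finite quotient of $G^{\mathrm{ab}}$ separates the points of the support of $\overline u$. So $\overline u$ is itself a group element. After multiplying $u$ by a trivial unit we may assume that $\overline u=1$. Then $g_Q=1$ for all $Q$. Thus $\Delta_u(\rho)=1$ for every representation with finite image over $\C$, and hence over every field of characteristic zero.\\
Step 2:\\
Let $k$ be finite, so that $\rho$ factors through a finite group $Q$. After enlarging $k$, the class of $\rho$ in the Grothendieck group of $kQ$-modules is the reduction of a virtual representation of $Q$ over a discrete valuation ring of characteristic zero. This is the surjectivity of the decomposition map \cite[Theorem 33]{Se}. So $\Delta_u(\rho)=1$ by Step 1.\\
Step 3:\\
In general $\rho$ is defined over a finitely generated subring $A$ of $k$. The residue fields of the maximal ideals of $A$ are finite, and the intersection of these ideals is zero. By Step 2 the element $\Delta_u(\rho)-1$ lies in this intersection.
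\end{proof}

\begin{corollary}
Let $G$ be a torsion free group.
\begin{itemize}
\item[i)] For every homomorphism from $G$ to a finite group $Q$, the image of $\Wh(G)\to\Wh(Q)$ lies in the finite subgroup $SK_1(\Z Q)$.
\item[ii)] For every homomorphism $\pi$ from $G$ to an abelian group $A$ and every $u\in GL_n(\Z G)$, the element $\det\pi(u)\in\Z A$ is a trivial unit. In particular $\pi$ maps all units of $\Z G$ to trivial units.
\end{itemize}
\end{corollary}

\begin{proof}
Assertion i) is (4.10) for the complex representations of $Q$. Assertion ii) follows from (4.10) because the characters $A\to\C^\times$ separate the elements of $\Z A$.
\end{proof}

\begin{corollary}
Let $f:K\to K'$ be a homotopy equivalence of finite connected $CW$-complexes with fundamental group $\Gamma$. Let $\rho:\Gamma\to GL_d(k)$ be a representation over a field such that $H_*(K;\rho)=0$. Suppose that $\Gamma$ is torsion free or, more generally, that $\rho$ factors through a torsion free quotient of $\Gamma$. Then the Reidemeister torsions agree:
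$$
\tau_\rho(K)\,=\,\tau_\rho(K')\quad\text{in}\quad k^\times/\pm\det\rho(\Gamma).
\eqno(4.12)
$$
If $K$ and $K'$ are closed Riemannian manifolds and $\rho$ is a real orthogonal representation, then their Ray-Singer torsions agree as well.
\end{corollary}

\begin{proof}
The two sides of (4.12) differ by $\det\rho(u)$, where $u$ represents the Whitehead torsion of $f$ \cite{Mi}. Apply Theorem 4.3 to the image of $u$ over the torsion free quotient. The last assertion follows from the equality of Reidemeister and Ray-Singer torsion \cite{Ch},\cite{Mu}.
\end{proof}

\begin{remark}
The hypothesis on $\Gamma$ cannot be omitted. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, but they are distinguished by their Reidemeister torsions {\rm \cite{Mi}}.
\end{remark}

\end{document}
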